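\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{open}[theorem]{Open Problem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\B}{\mathcal B}
\newcommand{\K}{\mathcal K}
\newcommand{\A}{\mathcal A}
\newcommand{\HH}{\mathcal H}
\newcommand{\pv}{\operatorname{p.v.}}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title{Optimal regularity of the trace of nonlocal minimal graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A nonlocal minimal graph of order $s\in(0,1)$ may jump at the boundary of its domain, so that its trace from inside is an unknown of the problem.

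We prove, in every dimension, that if the domain and the exterior datum are smooth, then the trace is of class $C^{2/(1-s)}$ on the whole boundary and of class $C^\infty$ wherever there is a jump. At the points with no jump, the trace agrees with the datum to order $2/(1-s)$.

This order of contact is optimal for every $s$. The H\"older exponent is optimal as well, at least when $2/(1-s)$ is not an odd integer.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Points of stickiness and points of continuity}

Nonlocal minimal graphs are continuous up to the boundary from inside \cite{DSV16}, but their trace need not coincide with the exterior datum \cite{DSV17,DSV20a}. The boundary thus splits into \emph{points of stickiness}, where the graph jumps, and \emph{points of continuity}.

For graphs of dimension at least two, points of the first kind can accumulate at points of the second kind. The surface is vertical at the former and tangent to the datum at the latter, so it is not $C^1$ up to the boundary near such a transition. We show that \emph{the trace is much more regular than the surface}. It is always of class $C^2$, and its regularity tends to infinity as $s\to1$.

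\subsection{Regularity of the trace}

Let $n\ge2$ and $s\in(0,1)$. Following \cite{CRS}, the $s$-perimeter of $E\subset\R^{n+1}$ in an open set $U$ is
\[
{\rm Per}_s(E;U):=\frac12\iint_{\R^{2n+2}\setminus(U^c\times U^c)}\frac{|\chi_E(X)-\chi_E(Y)|}{|X-Y|^{n+1+s}}\,dX\,dY .
\]

\begin{defn}
A measurable function $u:\R^n\to\R$ is an $s$-minimal graph in an open set $\Omega\subset\R^n$ if, for every bounded Lipschitz set $U\Subset\Omega\times\R$, its subgraph minimizes ${\rm Per}_s(\,\cdot\,;U)$ among the sets that agree with it outside $U$.
\end{defn}

If $g$ is the exterior datum, the \emph{trace} and the \emph{jump} of $u$ at $x\in\partial\Omega$ are
\[
f(x):=\lim_{\Omega\ni y\to x}u(y)\qquad\text{and}\qquad J(x):=f(x)-g(x).
\]

The known results on $f$ are due to Dipierro, Savin and Valdinoci. Suppose that $\partial\Omega$ is flat and $g=0$ near a point $x_0$ with $J(x_0)=0$. They proved in \cite[Theorem 1.4]{DSV20b}, for $n=2$, that
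\begin{equation}\label{old}
|u(x)|\le C|x-x_0|^{\frac{3+s}2},
\end{equation}
so that the derivative of the trace vanishes at $x_0$. Recently, in \cite{DSV26}, they extended \eqref{old} to all $n$. They also showed there that $f$ is $C^{1,\gamma}$, for some $\gamma>0$, near each point of stickiness, when $\Omega$ is $C^{2,1}$ and $g$ is continuous. To our knowledge, no higher regularity was known at points of stickiness, and $\nabla f$ was not known to be continuous across a transition.

Throughout the paper,
\[
p:=\frac2{1-s}\in(2,+\infty),
\]
and $C^q$ means $C^{k,\alpha}$, where $q=k+\alpha$ with $k$ an integer and $\alpha\in(0,1]$. Our main result is the following.

\begin{theorem}\label{MAIN}
Let $n\ge2$ and $s\in(0,1)$. Let $\Omega$ be of class $C^\infty$ in $B_1$ and let $g\in C^\infty(B_1)$. Let $u$ be an $s$-minimal graph in $\Omega$, bounded in $B_1$, with $u=g$ in $B_1\setminus\Omega$. Then
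\begin{equation}\label{m1}
f\in C^{\frac2{1-s}}(\partial\Omega\cap B_{1/2}).
\end{equation}
Moreover, $f$ is of class $C^\infty$ in $\{J\ne0\}\cap B_{1/2}$, and in this set
\begin{equation}\label{m2}
|D^kJ|\le C_k\,|J|^{1-\frac kp}\qquad\text{for every }k\ge1 .
\end{equation}
In particular, if $x,x_0\in\partial\Omega\cap B_{1/2}$ and $J(x_0)=0$, then
\begin{equation}\label{m3}
|f(x)-g(x)|\le C\,|x-x_0|^{\frac2{1-s}} .
\end{equation}
The constants depend only on $k$, $n$, $s$, $\Omega\cap B_1$, $g$ and $\|u\|_{L^\infty(B_1)}$.
\end{theorem}

Since $\frac{3+s}2<2<p$, at a point of continuity the trace has not only the tangent plane of the datum, but also its curvatures. The boundedness of $u$ is automatic for the Dirichlet problem in a bounded smooth domain with bounded datum, see \cite{DSV16,CL}.

\subsection{Optimality of the exponent}

The exponent $p$ has a heuristic explanation. Let $\sigma:=\frac{1+s}2$. In the flat case, linearization suggests that $u\approx a(x')\,x_n^\sigma$ with $a$ smooth. This profile ceases to be flat at the distance $h$ for which $|a|h^\sigma=h$, namely $h=|a|^p$, and one expects a jump of this size. Exponents arbitrarily close to $p$ already appear in \cite{DSV17}, in a lower bound for the jump caused by a small perturbation of a half-plane. At a simple zero of $a$ the trace should then behave like $|x_1|^{p-1}x_1$. We prove that this happens, already in the setting of \eqref{old}.

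\begin{theorem}\label{SHARP}
Let $n\ge2$ and $s\in(0,1)$. There is a bounded $s$-minimal graph $u$ in $\R^{n-1}\times(0,4)$, odd in $x_1$ and vanishing in $\R^{n-1}\times(-2,0)$, such that for some $c,C>0$ and all small $\tau>0$
\[
c\,\tau^{\frac2{1-s}}\le f(\tau e_1)\le C\,\tau^{\frac2{1-s}}\qquad\text{and}\qquad u(\tau e_1+\tau e_n)\ge c\,\tau^{\frac{3+s}2}.
\]
If $p$ is not an odd integer, then $f$ is not of class $C^q$ near the origin for any $q>p$.
\end{theorem}

Thus the exponent in \eqref{old} is the best possible inside the domain, while on the trace the best exponent is the one in \eqref{m3}. We leave one point unsettled.

\begin{open}[Odd values of $p$]
For $s=\frac13,\frac35,\frac57,\dots$ the function $|\tau|^{p-1}\tau$ is a polynomial, so Theorem~\ref{SHARP} gives the optimality of \eqref{m3} but not that of \eqref{m1}. Is \eqref{m1} optimal for these values too? Data with a nonzero normal slope are natural candidates, since they break the symmetry between upward and downward jumps.
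\end{open}

\subsection{Organization of the paper}

Section~\ref{S2} describes the surface near the boundary and differentiates its equation along vector fields tangent to $\partial\Omega$.

Section~\ref{S3} develops a linear theory near points of stickiness, uniformly in the size of the jump. Its first steps are variants of the boundary Harnack arguments of \cite{DSV26,RS}, and its blow-up method follows \cite{CROS,AR}. For obstacle problems driven by linear, translation invariant operators, the smoothness of the regular part of the free boundary is proved in \cite{JN,KRS,AR}. Here the kernel depends on a surface which is only $C^{1,\sigma}$, and for this reason we take only tangential derivatives.

In Section~\ref{S4} we construct barriers that carry information from the scale $|J|^{1/p}$ down to the scale $|J|$ with no loss. Theorems~\ref{MAIN} and~\ref{SHARP} are proved in Sections~\ref{S5} and~\ref{S6}.

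\section{The linearized equation}\label{S2}

We set $K(Z):=|Z|^{-n-2\sigma}$ for $Z\in\R^{n+1}$, and note that
\[
2\sigma=1+s,\qquad \sigma-s=1-\sigma=1/p .
\]
Points of $\R^{n+1}$ are written $X=(x,x_{n+1})$. Balls are denoted by $B$ in $\R^n$ and by $\B$ in $\R^{n+1}$.

Theorem~\ref{MAIN} is local. After a translation and a dilation, we assume that its hypotheses hold in $B_{20}$, that $g\in C_c^\infty(\R^n)$, and that $\partial\Omega\cap B_{20}$ is a graph through the origin with small $C^2$ norm. The signed distance $d$ from $\partial\Omega$, positive in $\Omega$, and the projection $\bar x$ of $x$ on $\partial\Omega$ are then smooth. Any boundary point can serve as the origin. Hence \emph{an estimate for $u$ proved near the origin holds in $\Omega\cap B_{10}$}, and we use it there without comment. We write $a\approx b$ if $ca\le b\le Ca$.

Let $E$ be the subgraph of $u$ and $\nu$ its outer normal. Above $B_{10}$, let $\Sigma$ be the graph of $u$ over $\Omega$, and let $W:=\partial E\cap(\partial\Omega\times\R)$ be the \emph{wall}. We put
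\[
v:=u-g,\qquad \rho(X):=\big(d(x)^2+(x_{n+1}-g(x))^2\big)^{1/2}.
\]
Functions on $\R^n$ are identified with functions on the graph of $u$. In particular, $Y=(y,u(y))$ in every integral with respect to $dy$.

We use the following known facts.

\begin{itemize}
\item[(F1)] A bounded $s$-minimal graph in $B_2$ is smooth, and its derivatives of every order in $B_{1/2}$ are bounded in terms of its oscillation in $B_2$, see \cite[Theorem 1.1]{CC} and \cite[Theorem 1.5]{Fall}. Moreover, by \cite{CRS},
\begin{equation}\label{EL}
\pv\int(\chi_E-\chi_{E^c})(Y)\,K(Y-X)\,dY=0\qquad\text{for }X\in\Sigma .
\end{equation}
\item[(F2)] If the boundary of a set is a $C^{1,\sigma}$ graph in $\B_1$ and satisfies \eqref{EL} there, then its derivatives of every order in $\B_{1/2}$ are bounded in terms of its $C^{1,\sigma}$ norm. This is the Schauder bootstrap of \cite{BFV}, see also \cite{Fall}.
\item[(F3)] Let $F$ minimize the $s$-perimeter in $\B_1$ among the sets that contain $\mathcal O\cap\B_1$, where $\mathcal O$ is a $C^2$ domain, and let $0\in\partial F\cap\partial\mathcal O$. Then $\partial F$ is a $C^{1,\sigma}$ graph in a ball about $0$. The radius and the norm depend only on $n$, $s$ and the $C^2$ norm of $\partial\mathcal O$. See \cite[Theorem 1.1 and Section 2]{CDS}.
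\end{itemize}
We also recall that $E$ is a minimizer in every bounded Lipschitz subset of $\Omega\times\R$, compactly contained or not \cite{Lom}.

The first statement below is a quantitative form of \cite[Lemma 3.1]{DSV20b}.

\begin{lemma}\label{geo}
\begin{itemize}
\item[(i)] For every $\eta\in(0,\frac12)$ there is $\e>0$ such that, for $x,y\in\Omega\cap B_{10}$,
\[
d(x)+|x-y|\le\e|v(x)|\quad\Longrightarrow\quad|v(y)-v(x)|\le\eta|v(x)|.
\]
\item[(ii)] There is $c_0>0$ such that, if $X\in\Sigma\cup W$ and $\rho=\rho(X)>0$, then $\partial E\cap\B_{c_0\rho}(X)$ lies in $\overline\Omega\times\R$ and is a graph over its tangent plane at $X$, with $|\nu(Y)-\nu(Y')|\le C(|Y-Y'|/\rho)^\sigma$.
\item[(iii)] For every ball $\B_\ell$ and $t>0$, we have $\HH^n\big((\Sigma\cup W)\cap\B_\ell\cap\{\rho<t\}\big)\le C\ell^{n-1}\min\{t,\ell\}$.
\end{itemize}
\end{lemma}

\begin{proof}
We first prove (ii) when $d(x)\le\e_0\rho$, with $\e_0$ small. Rescale so that $\rho=1$. By symmetry we may assume $x_{n+1}>g(x)$, so that $E\subset\overline\Omega\times\R$ in a ball $\B_c(X)$. Let $\zeta\ge0$ be a standard bump supported in $\B_{\e_0^{1/4}}(X)$, with $\zeta(X)=1$. Let $\tau\in[0,d(x)]$ be the largest number for which $\mathcal O:=\{Y:d(y)<\tau\zeta(Y)\}$ does not meet $E$ in $\B_c(X)$. Then $\partial\mathcal O$ has bounded $C^2$ norm and touches $\partial E$ in the support of $\zeta$. Also, $E^c$ is a minimizer in $\B_c(X)$ with obstacle $\mathcal O$. The claim follows from (F3).

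Suppose that the implication in (i) fails, and rescale so that $|v(x)|=1$. Along a short path from $x$ to $y$ we find $X_1,X_2\in\Sigma$ with $\rho\approx1$, $d\le C\e$ and $X_2=X_1+\eta e_{n+1}+O(\e)$. The previous step applies at both points. Hence, for small $\lambda$, the ball $\B_\lambda(X_i)$ contributes $O(\lambda^{\sigma-s})$ to \eqref{EL} at $X_i$. The function $K\chi_{\{|Z|>\lambda\}}$ has total variation $C\lambda^{-1-s}$. Subtracting the two equations, we thus get
\[
\int_{|Z|>\lambda}\big(\chi_E(X_1+Z)-\chi_E(X_1+\eta e_{n+1}+Z)\big)K(Z)\,dZ\le C\lambda^{\sigma-s}+C\e\lambda^{-1-s}.
\]
The integrand is nonnegative, and the layer of thickness $\eta$ below the exterior datum contributes at least $c\eta$. Choosing first $\lambda$ and then $\e$ small, we reach a contradiction. This proves (i).

Exchanging $x$ and $y$ in (i), we find
\begin{equation}\label{osc}
|v(y)|\le C\big(|v(x)|+d(x)+|x-y|\big).
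\end{equation}
If $d(x)\ge\e_0\rho$, the oscillation of $u$ in $B_{d(x)/2}(x)$ is therefore at most $Cd(x)$, and (ii) follows from (F1).

Finally, for $t\le\ell$, the set $\B_\ell\cap\{t/2\le\rho<t\}$ is covered by $C(\ell/t)^{n-1}$ balls of radius $ct$, each carrying area at most $Ct^n$. The set $\B_\ell\cap\{\rho\ge\ell\}$ is covered by $C$ balls of radius $c\ell$. A dyadic sum gives (iii).
\end{proof}

By (i), the restriction of $v$ to $\Omega$ extends continuously to the boundary. Let $\Gamma$ be the graph of $f$ and let $\delta(X):={\rm dist}(X,\Gamma)$. By (i) and \eqref{osc}, on $\Sigma$ we have
\begin{equation}\label{rho}
\rho\approx d+|J(\bar x)|,\qquad d\le\delta\le C\rho,\qquad\text{and}\qquad \delta\ge\eta\rho\ \Longrightarrow\ d\ge c_\eta\rho .
\end{equation}
Where $d\ge c\rho$, (F1) gives $|D^ju|\le C_jd^{1-j}$ for $j\ge1$.

We denote by $\nabla_\Sigma$ the derivatives along $\Sigma$. For a weight $\Lambda>0$, we write $\varphi=O_a(\Lambda)$ if
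\[
|\varphi|\le C\Lambda\quad\text{and}\quad|\nabla_\Sigma^j\varphi|\le C_{j,\e}\,\Lambda\,(\delta/\rho)^{a-\e}\,\delta^{-j}\quad\text{for all $j\ge1$ and $\e>0$.}
\]
By (F2), $|\nabla_\Sigma^j\nu|\le C_j\delta^{-j}$. Interpolating with (ii), and using that $\nu$ is horizontal on the wall, we obtain
\begin{equation}\label{nu}
\nu=O_\sigma(1),\qquad 0<\nu_{n+1}\le C(\delta/\rho)^\sigma\qquad\text{on }\Sigma .
\end{equation}

The linearized operator is
\[
Lw(x):=\pv\int_{\R^n}\big(w(y)-w(x)\big)K(Y-X)\,dy .
\]
We shall often use two bounds, valid for $x\in\Omega\cap B_9$. The first is
\begin{equation}\label{kill}
\int_{B_{10}\setminus\Omega}K(Y-X)\,dy\ge c\rho^{-2\sigma}.
\end{equation}
The second says that, if $\ell\le c_0\rho$ and $b\in C^2(\B_\ell(X))$, then
\begin{equation}\label{near}
\Big|\pv\int_{|Y-X|<\ell}\big(b(Y)-b(X)\big)K(Y-X)\,dy\Big|\le C\ell^{-2\sigma}\big(\ell\|Db\|_\infty+\ell^2\|D^2b\|_\infty\big).
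\end{equation}
Indeed, $dy=\nu_{n+1}d\HH^n$, the leading part of the integrand is odd, and the rest is integrable by Lemma~\ref{geo}(ii), since $\sigma>s$.

To differentiate \eqref{EL} repeatedly we need more general kernels. For $r\in(0,1]$, a \emph{kernel of scale $r$} is a finite sum of terms $a(x,y)P(Y-X)$, where $|D^ja|\le C_jr^{-j}$ for $j\ge0$, and $P$ is even, smooth away from $0$ and homogeneous of degree $-n-1-s$. For such a kernel and $N\ge1$, let
\begin{align*}
I[\K](x)&:=\frac12\pv\int_{\R^{n+1}}(\chi_E-\chi_{E^c})(Y)\,\K(X,Y)\,dY,\\
I[\K;w_1,\dots,w_N](x)&:=\pv\int_{\R^n}\partial_{y_{n+1}}^{N-1}\K(X,Y)\prod_{i=1}^N\big(w_i(y)-w_i(x)\big)\,dy .
\end{align*}
We regard $I[\K]$ as the case $N=0$. Thus $I[K]=0$ and $I[K;w]=Lw$. Comparing $E$ with its tangent half-space in $\B_{c_0\rho}(X)$, we see that
\begin{equation}\label{I0}
|I[\K]|\le C\rho^{-s}\qquad\text{if $\K$ has scale $1$.}
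\end{equation}

Given $\xi\in C^\infty_c(B_4;\R^n)$, we write $\xi w$ for $\xi\cdot\nabla w$ in $\Omega$, extended by zero outside $\Omega$. We call $\xi$ \emph{tangent} if it is tangent to $\partial\Omega$. We set
\[
V:=(\xi,\xi\cdot\nabla g),\qquad D_\xi\K:=V(x)\cdot\nabla_X\K+{\rm div}_Y\big(\K\,V(y)\big).
\]
If $\K$ has scale $r$ and $|D^j\xi|\le C_jr^{-j}$, then $rD_\xi\K$ has scale $r$. To see this, write $V(y)-V(x)=\int_0^1DV(x+t(y-x))\,dt\,(y-x)$.

\begin{lemma}\label{diff}
In $\Omega\cap B_9$ we have
\begin{equation}\label{lin}
L(\xi v)=-I[D_\xi K]+\int_WK(Y-X)\,V\cdot\nu\,d\HH^n,
\end{equation}
and the last term vanishes if $\xi$ is tangent. Suppose that $\xi$ is tangent, and that the $w_i$ are bounded, smooth in $\Omega$ and zero outside $\Omega\cap B_4$, with $\xi w_i\in L^1$. Then, for $N\ge0$,
\begin{equation}\label{leib}
\begin{split}
\xi I[\K;w_1,\dots,w_N]={}&I[D_\xi\K;w_1,\dots,w_N]+I[\K;\xi v,w_1,\dots,w_N]\\
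&+\sum_{i=1}^NI[\K;w_1,\dots,\xi w_i,\dots,w_N].
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
Note that $\xi v\in L^1$, by Lemma~\ref{geo}(iii). First multiply $\K$ by a smooth radial cutoff that removes $\{|Y-X|<\e\}$. Let $\phi_\tau$ be the flow of $\xi$. Evaluate the integral at $\phi_\tau(x)$ and change variables by the flow of $V$. Then the kernel is replaced by its pull-back, $E$ by the subgraph of $g+v\circ\phi_\tau$, and $w_i$ by $w_i\circ\phi_\tau$. If $\xi$ is tangent, $\phi_\tau$ preserves $\Omega$, and differentiating these three objects at $\tau=0$ gives the three terms in \eqref{leib}. If $\xi$ is not tangent and $N=0$, the distributional derivative of $v$ also has a part on $\partial\Omega$, which gives the integral over $W$ in \eqref{lin}.

Near $X$ the surface is smooth and every integrand is odd in $Y-X$ to leading order. This includes the terms in which the cutoff is differentiated. The cutoff therefore causes errors $O(\e^{1-s})$, locally uniformly in $\Omega$, and we can let $\e\to0$.
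\end{proof}

\section{Linear estimates at points of stickiness}\label{S3}

Let $X_0\in\Gamma$ with $\rho(X_0)>0$. We say that $X_0$ is in \emph{normalized position} when it has been translated to the origin and the picture has been dilated so that $\rho(X_0)$ is a large fixed constant. Then $S:=\partial E\cap\B_1$ is a graph with small $C^{1,\sigma}$ norm in the horizontal direction $e:=\nu(X_0)$. No constant in this section depends on the original size of the jump.

We parametrize $S$ by the projection $z$ on $e^\perp$. Then $dy=m\,dz$, where $m:=\nu_{n+1}/(\nu\cdot e)$ is positive on $\Sigma$ and zero on $W$. We define
\[
\A\varphi(X):=\pv\int_S\big(\varphi(Y)-\varphi(X)\big)K(Y-X)\,dz,\qquad T(\ell):=\int_{|Y|>\ell}K(Y)\,dy .
\]
By \eqref{kill}, $T(1)\approx1$. We claim that, in $\Sigma\cap\B_{1/2}$,
\begin{equation}\label{jac}
(\A+q)m=-\int_{|Y|>1}K(Y-X)\,dy,\qquad Lw=(\A+q)(mw)\ \text{ if $w=0$ outside $\B_1$,}
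\end{equation}
where $q$ is a function on $\B_{1/2}$ which is bounded together with all its derivatives.

To check this, regularize $K$ as above and let $\mathcal M(X)$ be half the integral in \eqref{EL}. By the divergence theorem, $\partial_{n+1}\mathcal M=-\int K\,dy$ and $\partial_e\mathcal M=-\int_SK\,dz+q$, where $q$ collects the integrals over $E\cap\partial\B_1$ and $E\setminus\B_1$. The vector $e_{n+1}-m(X)e$ is tangent to $\Sigma$, so the derivative of $\mathcal M$ along it tends to zero as the regularization is removed. This is the first identity, and the second follows from it.

\begin{lemma}\label{AP}
Let $\ell\le1/4$ and $G:=L(w\chi_{\B_{4\ell}})$. Suppose that $(mw)^+$, extended by zero to $W$, is continuous in $S\cap\B_{4\ell}$. There is $C_*$ such that, if $w$ is smooth and
\[
G\ge C_*\ell^{-2\sigma}\sup_{\B_{4\ell}}(mw)^+\qquad\text{in }\{w>0\}\cap\B_{2\ell},
\]
then $w\le0$ in $\Sigma\cap\B_\ell$. Consequently, if $w$ is smooth in $\Sigma$ and $mw$ tends to zero on $\Gamma$, then
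\begin{equation}\label{bh}
\sup_{\Sigma\cap\B_\ell}|w|\le\frac C{T(4\ell)}\Big(\ell^{-2\sigma}\sup_{\Sigma\cap\B_{4\ell}}|mw|+\sup_{\Sigma\cap\B_{2\ell}}|G|\Big).
\end{equation}
\end{lemma}

\begin{proof}
Let $\varphi:=mw\chi_{\B_{4\ell}}$ and $\Lambda:=\sup\varphi^+$. Suppose that $\varphi(X_1)>0$ for some $X_1\in\B_\ell$. Take a smooth $\zeta\ge0$ with $\zeta(X_1)=0$ and $\zeta=1$ outside $\B_{\ell/2}(X_1)$. Then $\varphi-\Lambda\zeta$ has a positive maximum at a point of $\Sigma\cap\B_{2\ell}$. There, by \eqref{jac} and the analogue of \eqref{near} for $\A$, we have $G\le\Lambda\A\zeta+C\Lambda\le C\Lambda\ell^{-2\sigma}$. This is a contradiction if $C_*>C$.

For \eqref{bh}, apply the first part to $\pm w-M$ with $M>0$ constant, and use that $-L\chi_{\B_{4\ell}}\ge cT(4\ell)$ in $\B_{2\ell}$.
\end{proof}

\begin{corollary}\label{lip}
If $\xi$ is tangent, then $|\xi v|\le C$. In particular, $J$ is Lipschitz.
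\end{corollary}

\begin{proof}
Where $\delta\ge c\rho$, the whole gradient is bounded, by \eqref{rho} and (F1). At the other points, put the nearest point of $\Gamma$ in normalized position, without changing the values of $w:=\xi v$. The function $mw=-V\cdot\nu/(\nu\cdot e)$ is bounded and continuous, and it vanishes on $W$. By \eqref{I0} and \eqref{lin}, $|Lw|\le C$. Since $|w|\,dy\le C\,d\HH^n$, Lemma~\ref{geo}(iii) gives $\int_{|Y|>1}|w|K\,dy\le C$. We conclude by \eqref{bh} with $\ell=1/4$.
\end{proof}

Hence, in the variable $z$ and up to a reflection, $\Sigma$ is a uniformly Lipschitz epigraph near the origin, and $W$ is its complement. We need three more known facts.

\begin{itemize}
\item[(F4)] Two continuous functions which are positive and $\sigma$-harmonic in an entire Lipschitz epigraph, and vanish outside it, are proportional. This is the boundary Harnack principle of \cite{Bog,RS}, applied in large balls.
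\item[(F5)] If $\varphi$ is bounded and vanishes in $\{z_n\le0\}$, and $(-\Delta)^\sigma\varphi=F$ in $B_1^+$, then $\|\varphi/z_n^\sigma\|_{C^{0,1}(B_{1/2}^+)}\le C(\|\varphi\|_\infty+\|F\|_{C^{0,1}})$, see \cite[Theorem 1.4]{AR}.
\item[(F6)] On a smooth piece of $S$, the operator $\A+q$ is an elliptic pseudodifferential operator of order $2\sigma>1$, so the interior Schauder estimates apply \cite{Tay}. Namely, let $\delta=\delta(X)$, and let $\varphi$ be smooth in $\Sigma\cap\B_{\delta/2}(X)$ and zero elsewhere. For all $k\ge0$ and every constant $\lambda$,
\[
\delta^{k+1}|\nabla_\Sigma^{k+1}\varphi(X)|\le C_k\Big(\sup|\varphi|+\sum_{j\le k}\delta^{2\sigma+j}\sup_{\B_{\delta/4}(X)}\big|\nabla_\Sigma^j\big((\A+q)\varphi-\lambda\big)\big|\Big).
\]
The constant $\lambda$ is allowed because testing against a bump bounds $\delta^{2\sigma}|\lambda|$ by the right-hand side. The same estimate holds for $L$, in balls of radius comparable to $d$, where $d\ge c\rho$.
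\end{itemize}

A \emph{blow-up sequence} consists of points in normalized position, possibly on different graphs with the same structural constants, and of radii $\ell_j\to0$. We dilate by $1/\ell_j$ and call $\A_j$ the rescaled operators. Along a subsequence, the surfaces converge to $\R^n$ in $C^{1,\sigma}_{\rm loc}$, and the domains $D_j$ corresponding to $\Sigma$ converge to a Lipschitz epigraph $D_\infty$.

We have the following compactness property. Let $\varphi_j$ be continuous, locally uniformly bounded, smooth in $D_j$ and zero outside $D_j$. \emph{If $\A_j(\varphi_j\chi_{\B_R})$ is uniformly bounded in $D_j\cap\B_{R/2}$ for each large $R$, then a subsequence of $\varphi_j$ converges locally uniformly.} Indeed, equicontinuity in the interior follows from (F6). At a point $X_1\in\partial D_j$, the wall has positive density at all scales, so for $X\in D_j$
\[
\A_j\big(|\cdot-X_1|^\theta\chi_{D_j}\big)(X)\le(C\theta-c)\,|X-X_1|^{\theta-2\sigma}.
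\]
For small $\theta$, the maximum principle then gives $|\varphi_j|\le C|X-X_1|^\theta$ near $X_1$. Since $\A_j$ is symmetric, the equations pass to the limit in the sense of distributions, with $\A_j$ replaced by a negative multiple of $(-\Delta)^\sigma$.

\begin{lemma}\label{dens}
For $\e\in(0,\sigma)$, $\ell\in(0,1]$ and $Y\in S$,
\begin{equation}\label{T}
T(\ell/2)\le CT(\ell),\qquad T(\ell)\ge c_\e\ell^{\e-\sigma},\qquad m(Y)\le C_\e\ell^{2\sigma}T(\ell)\Big(1+\frac{|Y|}\ell\Big)^{\sigma+\e}.
\end{equation}
If $X\in\Sigma$ and $\delta(X)=|X|\le1/4$, then $m(X)\ge c_\e\delta^{\sigma+\e}$.

For every blow-up sequence, $D_\infty$ is a half-space $\{z\cdot e'>0\}$, and a subsequence of $m_j:=m(\ell_j\,\cdot)/(\ell_j^{2\sigma}T(\ell_j))$ converges locally uniformly to a positive multiple of $(z\cdot e')_+^\sigma$.
\end{lemma}

\begin{proof}
\emph{Step 1: lower bounds.} Let $X\in\Sigma\cap\B_{1/4}$, and let $\zeta$ be a bump supported in $\B_{\delta/4}(X)$ with $\zeta(X)=1$. Take the largest $\lambda$ such that $m\ge\lambda\zeta$, so that $\lambda\le m(X)$. Evaluating \eqref{jac} at a contact point where $\zeta>0$, we get
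\begin{equation}\label{wh}
\int_{|Y-X|>\delta/2}K(Y-X)\,dy\le C\delta^{-2\sigma}m(X).
\end{equation}
For small $\ell$, the set $\Sigma\cap(\B_\ell\setminus\B_{\ell/2})$ contains a ball of $S$ of radius $c\ell$ on which $c\ell\le\delta\le|X|$. Integrating \eqref{wh} over this ball gives
\[
T(\ell/2)-T(\ell)\ge cT(2\ell)+c\ell^{-n-2\sigma}\int_{|Y|<\ell/4}dy .
\]
It follows that, for some $\e_0\in(0,\sigma)$ and all $\ell\le\ell'\le1$,
\begin{equation}\label{T2}
T(\ell)\ge c(\ell'/\ell)^{\e_0}T(\ell'),\qquad\int_{|Y|<\ell}dy\le C\ell^{n+2\sigma}T(\ell).
\end{equation}
The second inequality implies $T(\ell/2)\le CT(\ell)$.

\emph{Step 2: upper bound.} Let $a:=2\sigma-\e_0$, $P(Y):=(\ell^2+|Y|^2)^{a/2}$ and $\lambda:=\sup_Sm/P$. We claim that
\begin{equation}\label{carl}
\lambda\le C\ell^{\e_0}T(\ell).
\end{equation}
By \eqref{T2} the right-hand side is bounded below. So we may assume that $\ell\le1/4$ and that the supremum is attained at some $X\in\Sigma\cap\B_{1/4}$. Let $\ell':=\ell+|X|$. By \eqref{jac},
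\[
\int_S(\lambda P-m)(Y)\,K(Y-X)\,dz=\A(\lambda P-m)(X)\le C\lambda(\ell')^{-\e_0}+C .
\]
The integrand is nonnegative. Restrict it to $\B_{\eta\ell'}(X)$, where $K\ge(\eta\ell')^{-n-2\sigma}$. By \eqref{T2}, the integral is at least $c\eta^{-2\sigma}\lambda(\ell')^{-\e_0}-C_\eta T(\ell')$. For small $\eta$ we get $\lambda\le C(\ell')^{\e_0}T(\ell')$, and \eqref{carl} follows from \eqref{T2}.

\emph{Step 3: blow-up.} By \eqref{carl}, $m_j\le C(1+|z|)^a$ with $a<2\sigma$. By \eqref{jac}, $|\A_jm_j|\le C/T(\ell_j)\to0$ locally in $D_j$. Hence a subsequence converges to a function $m_\infty\ge0$ which is $\sigma$-harmonic in $D_\infty$ and zero outside. By dominated convergence,
\begin{equation}\label{Tlim}
\frac{T(R\ell_j)}{T(\ell_j)}\longrightarrow\int_{|z|>R}\frac{m_\infty(z)}{|z|^{n+2\sigma}}\,dz .
\end{equation}
Taking $R=1$ shows that $m_\infty\not\equiv0$, and so $m_\infty>0$ in $D_\infty$.

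Let $\xi$ be tangent. By Corollary~\ref{lip} and its proof, the same compactness applies to $m_j\,\xi v$, and by (F4) the limit is a multiple of $m_\infty$. Thus the vector field $\Xi:=(\xi,\xi u)$, which is tangent to $\Sigma$, converges locally uniformly in $D_\infty$ to a constant vector $\Xi_\infty$. Since $dx=m\,dz$, we have ${\rm div}_z(m\Xi)=m\,{\rm div}_x\xi$, and the right-hand side disappears in the blow-up. So $\Xi_\infty\cdot\nabla m_\infty=0$ in $D_\infty$. As $m_\infty$ is continuous and $D_\infty=\{m_\infty>0\}$, the set $D_\infty$ is invariant in the direction $\Xi_\infty$.

There are $n-1$ such directions with independent horizontal parts, so $D_\infty$ is a half-space. By (F4), $m_\infty$ is a multiple of $(z\cdot e')_+^\sigma$.

The limit in \eqref{Tlim} is therefore $R^{-\sigma}$. Since the sequence was arbitrary, $T(\ell)/T(2\ell)\to2^\sigma$ uniformly as $\ell\to0$. Hence \eqref{T2} and \eqref{carl} hold with $\e_0=\sigma-\e$, which gives \eqref{T}. The lower bound for $m$ follows from \eqref{wh}, whose left-hand side is at least $cT(2\delta)$.
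\end{proof}

The next estimate says that solutions of $Lw=F$ are almost Lipschitz on $\Sigma$. This is what will allow us to differentiate the equation any number of times.

\begin{proposition}\label{schauder}
Let $w$ be smooth in $\Omega$ and zero outside $\Omega\cap B_4$, with $|w|\le C\rho^\sigma$. Let $X\in\Sigma$, and suppose that $Lw=O_{1-\sigma}(\rho^{-\sigma})$ in $\B_{c_0\rho(X)}(X)$. Then $w=O_1(\rho^\sigma)$ at $X$.
\end{proposition}

\begin{proof}
If $\delta(X)\ge c\rho(X)$, this follows from (F6). Otherwise, put the nearest point of $\Gamma$ in normalized position and divide $w$ by the original value of $\rho(X)^\sigma$. Then $|w|\le C(1+|Y|)^\sigma$. Since $\Sigma$ is a Lipschitz domain in $S$, the function $F:=Lw$ has a limit $F(0)$ at the origin, and $|F(Y)-F(0)|\le C_\e|Y|^{1-\sigma-\e}$.

\emph{Step 1.} We show that, for every $\gamma\in(\sigma,1)$,
\begin{equation}\label{holder}
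\osc_{\Sigma\cap\B_\ell}w\le C_\gamma\ell^\gamma\qquad\text{for }\ell\le1.
\end{equation}
Suppose not. By almost maximizing $\ell^{-\gamma}\osc_{\Sigma\cap\B_\ell}w$ over intervals $[\ell_*,1]$, we find a blow-up sequence and functions $w_j$, with $F_j:=Lw_j$, such that $\omega_j:=\osc_{\Sigma\cap\B_{\ell_j}}w_j$ satisfies
\[
\ell_j^{-\gamma}\omega_j\to\infty,\qquad\osc_{\Sigma\cap\B_{R\ell_j}}w_j\le2R^\gamma\omega_j\quad\text{for }1\le R\le1/\ell_j .
\]
Let $c_j$ be the value of $w_j$ at a point of $\Sigma\cap\B_{\ell_j}$ with $\delta\ge c\ell_j$, and set
\[
\varphi_j:=m_j\,\frac{w_j(\ell_j\,\cdot)-c_j}{\omega_j}.
\]
Fix $\e<(1-\gamma)/2$. By \eqref{T}, $|\varphi_j|\le C(1+|Z|)^{\gamma+\sigma+\e}$ and $\omega_jT(\ell_j)\ge c\ell_j^{\gamma-\sigma+\e}$. By \eqref{jac} and the continuity estimate for $F_j$, for each $R\ge4$ we have $\A_j(\varphi_j\chi_{\B_R})=G_{j,R}+o(1)$ uniformly in $D_j\cap\B_{R/2}$, where
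\[
G_{j,R}(Z):=\frac1{\omega_jT(\ell_j)}\Big(F_j(0)-\int_{|Y|>R\ell_j}(w_j-c_j)\,K(Y-\ell_jZ)\,dy\Big).
\]
Differentiating the kernel, we find in $\B_{R/2}$
\[
|DG_{j,R}|\le CR^{\gamma+\e-\sigma-1}+\frac{C\ell_j}{\omega_jT(\ell_j)}=CR^{\gamma+\e-\sigma-1}+o(1).
\]
Testing the equation against a bump of width $cR$ supported in $D_j$ then gives $|G_{j,R}|\le CR^{\gamma+\e-\sigma}+o(1)$.

Hence, along a subsequence, $\varphi_j\to\varphi$ locally uniformly. We apply (F5), rescaled, to $\varphi\chi_{B_R}$. It shows that the Lipschitz constant of $\varphi/m_\infty$ in $D_\infty\cap B_{R/4}$ is at most $CR^{\gamma+\e-1}$. Letting $R\to\infty$, we see that $\varphi/m_\infty$ is constant, and it is zero by the choice of $c_j$.

Thus $\varphi_j\to0$. By the limit equation and equicontinuity, $G_{j,4}\to0$ uniformly in $D_j\cap\B_2$. Now \eqref{bh}, applied to $w_j-c_j$ with $\ell=\ell_j$, and the doubling property in \eqref{T} give $\omega_j=o(\omega_j)$. This contradiction proves \eqref{holder}.

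\emph{Step 2.} Let $\delta=|X|$, $\B:=\B_{\delta/2}(X)$ and $\varphi:=m\,(w-w(0))\chi_\B$. By \eqref{nu} and \eqref{holder}, $|\varphi|\le C\delta^{\sigma+\gamma}$. In $\B_{\delta/4}(X)$,
\[
(\A+q)\varphi=F-\int_{Y\notin\B}\big(w(y)-w(0)\big)K(Y-\cdot)\,dy .
\]
The derivatives of order $j\ge1$ of the right-hand side are at most $C\delta^{\gamma-\sigma-j}$. By (F6), $|\nabla_\Sigma^j\varphi(X)|\le C\delta^{\sigma+\gamma-j}$. On the other hand, \eqref{nu} and Lemma~\ref{dens} give $|\nabla_\Sigma^j(1/m)(X)|\le C_{j,\e}\delta^{-\sigma-\e-j}$. Therefore $|\nabla_\Sigma^jw(X)|\le C\delta^{\gamma-\e-j}$ for all $j\ge1$, $\gamma<1$ and $\e>0$.
\end{proof}

\section{Useful barriers}\label{S4}

We return to the original variables. Let $\chi$ be the characteristic function of $\Omega\cap B_5$. In this section a function $b$ on $\R^{n+1}$, such as a power of $\rho$, is identified with $y\mapsto b(Y)\chi(y)$. All equations are considered in $\Omega\cap B_4$.

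\begin{lemma}\label{rough}
Let $P>0$ be smooth in $\{\rho>0\}$, with $|D^j\log P|\le C\rho^{-j}$ for $j=1,2$ and
\[
P(Y)\le C\,Q\,P(X),\qquad\text{where }Q:=\frac{(\rho(X)+|X-Y|)^2}{\rho(X)\rho(Y)}.
\]
Then, for small $\theta>0$ and any fixed $c'>0$,
\[
L(P^\theta)\le-cP^\theta\rho^{-2\sigma},\qquad\int_{(\Sigma\cup W)\setminus\B_{c'\rho}(X)}P^\theta(Y)K(Y-X)\,d\HH^n\le CP^\theta\rho^{-2\sigma}.
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{geo}(iii), the shell $|Y-X|\approx\ell\ge c'\rho$ contributes at most $C(\ell/\rho)^{1/2}\ell^{-2\sigma}$ to $\int Q^{1/2}K\,d\HH^n$. The sum over dyadic shells is at most $C\rho^{-2\sigma}$. Since $Q\ge c$, this gives the second inequality for $\theta\le1/2$.

Next, use $t^\theta-1\le2\theta t^{1/2}$ outside $\B_{c_0\rho}(X)$ and \eqref{near} inside. We find that $\Omega\cap B_5$ contributes at most $C\theta P^\theta\rho^{-2\sigma}$ to $L(P^\theta)$. By \eqref{kill}, its complement contributes at most $-cP^\theta\rho^{-2\sigma}$.
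\end{proof}

The lemma applies to $P=\rho$ and to $P=1/\rho$. It yields a maximum principle in which no condition is imposed on the trace.

\begin{lemma}\label{MP}
Let $w$ be bounded above, with $\int|w|(1+|y|)^{-n-2\sigma}dy<\infty$. Suppose that $w^+$ is continuous in $\Omega$ and zero outside $\Omega\cap B_4$. If $w$ is smooth and $Lw\ge0$ in $\{w>0\}$, then $w\le0$.
\end{lemma}

\begin{proof}
Subtracting an arbitrarily small multiple of $\rho^{-\theta}$, we may assume that $w<0$ where $\rho$ is small. Suppose that $M:=\sup w>0$. The supremum is not attained in $\Omega$, since $Lw<0$ at such a point. Hence a maximizing sequence tends to a point of stickiness, which we put in normalized position.

For small $\eta>0$ let $\tilde w:=w-M+\eta$. Then $\tilde w\le\eta$ everywhere and $\tilde w\le\eta-M$ outside $\Omega$. So $L(\tilde w\chi_{\B_1})\ge cM-C\eta$ in $\{\tilde w>0\}\cap\B_{1/2}$. For $\eta$ small, Lemma~\ref{AP} gives $w\le M-\eta$ in $\Sigma\cap\B_{1/4}$, a contradiction.
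\end{proof}

We now show that the graph is flat at the scales between $|J|$ and $1$, with a power rate. Let
\[
\omega(x):=\frac{|J(\bar x)|}{\rho}+\rho .
\]

\begin{lemma}\label{flat}
There is $\theta\in(0,1-\sigma)$ such that $|v|\le C\rho\,\omega^\theta$ in $\Omega$ and, for $x_0\in\partial\Omega$,
\begin{equation}\label{slow}
|J(\bar x)|\le C\big(|J(x_0)|+|x-x_0|^{1+\theta}\big).
\end{equation}
\end{lemma}

\begin{proof}
If $\xi$ is tangent, then $\xi v$ is bounded and $|L(\xi v)|\le C\rho^{-s}$. Lemmas~\ref{rough} and~\ref{MP}, applied to $\pm\xi v-C\rho^\theta$, give $|\xi v|\le C\rho^\theta$. Thus $|\nabla J|\le C|J|^\theta$ almost everywhere. Since $J$ is Lipschitz, \eqref{slow} follows by integration.

Fix $x_0\in\partial\Omega\cap B_1$. Let $h:=|J(x_0)|$ and $R(X):=|X-(x_0,g(x_0))|$, so that $R\ge c\rho$. Lemma~\ref{rough} applies to $P:=(h+R^{1+\theta})/\rho$ and gives a supersolution $b:=P^{\theta_1}$. We have $b\ge c\rho$ everywhere. By \eqref{slow}, $b\ge c$ on $W$ and on $\Sigma\cap\{d\le2|J(\bar x)|\}$.

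Now let $\xi$ be arbitrary. By \eqref{rho} and (F1), $|\xi v|\le C_1$ where $d\ge|J(\bar x)|$. Let $w$ be the truncation of $\xi v$ at the levels $\pm C_1$. If $d(x)>2|J(\bar x)|$, then $w=\xi v$ in a ball $\B_{c\rho}(X)$, because $J$ is Lipschitz. At such a point, by \eqref{lin} and the inequality $|\xi v|\,dy\le C\,d\HH^n$,
\[
|Lw|\le C\rho^{-s}+C\int_{(\Sigma\cup W)\setminus\B_{c\rho}(X)}b\,K\,d\HH^n\le Cb\rho^{-2\sigma}.
\]
At the remaining points $|w|\le Cb$. Lemma~\ref{MP} then gives $|w|\le Cb$ everywhere.

On the normal segment $\{\bar x=x_0\}$ we have $R\le C\rho$. Hence $|\nabla v|\le C(h/d+d^\theta)^{\theta_1}$ there, as long as $d\ge h$. Also $|v|\le Ch$ for $d\le h$. Integrating along the segment and decreasing $\theta$, we get $|v|\le C\rho\omega^\theta$.
\end{proof}

\begin{lemma}\label{powers}
There is $\theta'>0$ such that, for $\beta\in[\sigma/2,3\sigma/2]$,
\[
\rho^{2\sigma-\beta}L(\rho^\beta)=a(\bar x)\,k_\beta+O(\omega^{\theta'}),
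\]
where $a\approx1$ and the constant $k_\beta$ has the sign of $\beta-\sigma$. In particular $k_\sigma=0$.
\end{lemma}

\begin{proof}
The left-hand side is bounded, by \eqref{near} and the inequality $\rho(Y)\le\rho(X)+C|X-Y|$. So we may assume that $\omega=\omega(x)$ is small, and then $d\approx\rho$. Move $(\bar x,g(\bar x))$ to the origin, rotate and dilate so that $x=e_n$. Let $M:=\omega^{-\eta}$, with $\eta>0$ small.

In $B_M$, the functions $d$ and $g$ are within $CM^2\omega$, in $C^2$, of $y_n$ and of a linear function $\zeta\cdot y$ with $|\zeta|\le C$. By Lemma~\ref{flat}, $|J|\le CM^2\omega^\theta$ and then $|v|\le CM^2\omega^{\theta^2}$ in $B_M$. By (F1) and interpolation, the $C^2$ norm of $v$ in $B_{1/2}(e_n)$ is at most $C\omega^c$. Comparing the integrands, to second order in $B_{1/2}(e_n)$ and pointwise in the rest of $B_M$, we see that the left-hand side equals
\[
\pv\int_{\R^n}\frac{(y_n)_+^\beta-1}{\big(|y-e_n|^2+(\zeta\cdot(y-e_n))^2\big)^{\frac{n+2\sigma}2}}\,dy+O(M^C\omega^c)+O(M^{-\sigma/2}).
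\]
The last error accounts for the complement of $B_M$. For small $\eta$, both errors are positive powers of $\omega$.

Integrating in $y_1,\dots,y_{n-1}$, the integral becomes a positive multiple of
\[
k_\beta:=\pv\int_\R\frac{t_+^\beta-1}{|t-1|^{1+2\sigma}}\,dt .
\]
This is a convex function of $\beta\in(0,2\sigma)$, negative near $0$. It vanishes at $\sigma$ because $t_+^\sigma$ is $\sigma$-harmonic on the half-line.
\end{proof}

The error in Lemma~\ref{powers} is summable over the dyadic scales between $|J|$ and $1$. We can therefore correct $\rho^\sigma$ into a supersolution and a subsolution without changing its growth.

\begin{lemma}\label{barrier}
There are $0<\kappa'<\kappa<1-\sigma$ and $t_0\in(0,1)$ with the following property. Let $x_0\in\partial\Omega\cap B_1$, $h:=|J(x_0)|$, $r\in(0,1]$ and
\[
U:=\Omega\cap B_r(x_0)\cap\{\rho<t_0r\}.
\]
There are bounded functions $b_\pm$, continuous in $\Omega\cap B_5$, zero outside it and smooth in $U$, such that:
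\begin{itemize}
\item[(i)] $\mp Lb_\pm\ge c\rho^{-\sigma}\big((h/\rho)^\kappa+(\rho/r)^\kappa\big)$ in $U$;
\item[(ii)] $b_+\ge0$, and $b_+\ge cr^\sigma$ in $(\Omega\cap B_5)\setminus U$;
\item[(iii)] $b_-\le2\rho^\sigma$, and $b_-\le0$ outside $B_r(x_0)$;
\item[(iv)] $|b_\pm-\rho^\sigma|\le C\rho^\sigma(h/\rho+\rho/r)^{\kappa'}$ if $\bar x=x_0$ and $\rho\le r$.
\end{itemize}
The constants do not depend on $x_0$ or $r$.
\end{lemma}

\begin{proof}
Fix $0<\kappa<\min\{\theta',\sigma/2,1-\sigma\}$ and $\kappa':=\theta\kappa/2$. With $R$ as in the proof of Lemma~\ref{flat}, set
\[
t:=\frac\rho r,\qquad\lambda:=\frac{h+R(R/r)^\theta}\rho,\qquad H_\tau:=h^\tau+R^\tau(R/r)^{\theta\tau}\approx(\lambda\rho)^\tau .
\]
For a constant $A\ge1$ to be chosen, let
\[
b:=H_\kappa\,\rho^{\sigma-\kappa}+AH_\sigma-\rho^\sigma\min\{t^{\kappa'},\tfrac12\},\qquad b_\pm:=\rho^\sigma\pm b .
\]
Outside $B_r(x_0)$ we have $H_\sigma\ge R^\sigma\ge c(r^\sigma+\rho^\sigma)$, so (ii) and (iii) hold for large $A$. If $\bar x=x_0$, then $h\le C\rho$ and $\lambda\le h/\rho+Ct^\theta$, which gives (iv).

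We turn to (i). If $0<a\le1$, $\beta\ge0$ and $a+\beta<2\sigma$, then
\[
\big|L(R^a\rho^\beta)-R^aL(\rho^\beta)\big|=\Big|\pv\int\big(R^a(Y)-R^a(X)\big)\rho^\beta(Y)\chi(y)K\,dy\Big|\le C\rho^{a+\beta-2\sigma}.
\]
Here we used \eqref{near} close to $X$ and $|R^a(Y)-R^a(X)|\le|X-Y|^a$ elsewhere. Since $(1+\theta)\sigma\le1$, it follows for $\tau\in\{\kappa,\sigma\}$ that
\[
L(H_\tau\rho^{\sigma-\tau})=H_\tau L(\rho^{\sigma-\tau})+O(\rho^{-\sigma}t^{\theta\tau}).
\]
For $\tau=\sigma$ we use $L\chi\le-c\rho^{-2\sigma}$, and for the other powers we use Lemma~\ref{powers}. For small $t$, the truncation in the last term of $b$ changes $Lb$ by $O(r^{-\sigma})=O(\rho^{-\sigma}t^\sigma)$. Finally, $\omega\le C(\min\{1,\lambda\}+t)$ by \eqref{rho} and \eqref{slow}. Altogether, in $U$,
\[
\rho^\sigma\big(Lb+|L(\rho^\sigma)|\big)\le-c\lambda^\kappa-cA\lambda^\sigma-ct^{\kappa'}+C\big(\min\{1,\lambda\}^{\theta'}+t^{\theta'}\big)(1+\lambda^\kappa)+CAt^{\theta\kappa}.
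\]
Since $\kappa<\theta'$, the term $C\min\{1,\lambda\}^{\theta'}(1+\lambda^\kappa)$ is at most $c\lambda^\kappa/4$ when $\lambda$ is below a fixed $\lambda_0>0$. For $\lambda\ge\lambda_0$ it is at most $cA\lambda^\sigma$, if $A$ is large. Having fixed $A$, we absorb the other positive terms by taking $t_0$ small. The right-hand side is then at most $-c(\lambda^\kappa+t^{\kappa'})/2$, and (i) follows.
\end{proof}

\begin{corollary}\label{decay}
Let $x_0$, $h$ and $r$ be as above. Let $w$ be smooth in $\Omega$ and zero outside $\Omega\cap B_4$. Suppose that $|w|\le r^\sigma$ everywhere and that
\[
|Lw|\le\rho^{-\sigma}\big((h/\rho)^\kappa+(\rho/r)^\kappa\big)\qquad\text{in }\Omega\cap B_r(x_0).
\]
Then $|w|\le C\rho^\sigma$ at all points with $\bar x=x_0$.
\end{corollary}

\begin{proof}
Apply Lemma~\ref{MP} to $\pm w-Cb_+$, and use (iv) where $\rho\le r$. Where $\rho>r$ there is nothing to prove.
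\end{proof}

\section{Proof of Theorem~\ref{MAIN}}\label{S5}

We first estimate the terms produced by \eqref{leib}.

\begin{lemma}\label{multi}
Let $\K$ be a kernel of scale $r$ and let $N\ge0$. Let $w_1,\dots,w_N$ vanish outside $\Omega\cap B_4$, with $w_i=O_1(\rho^\sigma)$. Then, at the points of $\Omega\cap B_5$ where $\rho\le Cr$,
\[
I[\K;w_1,\dots,w_N]=O_{1-\sigma}\big(\rho^{-s-N(1-\sigma)}\big).
\]
\end{lemma}

\begin{proof}
Fix $X$ and let $\Lambda:=\rho^{-s-N(1-\sigma)}$. We split the integral, by a smooth partition of unity, into a ball $\B_{c\delta}(X)$ and dyadic shells $|Y-X|\approx\ell\ge c\delta$.

Let $N\ge1$, and take $\gamma<1$ close to $1$. For $\delta\lesssim\ell\le\rho$ and $|Y-X|\le\ell$ we have
\[
|w_i(y)-w_i(x)|\le C\rho^\sigma(\ell/\rho)^\gamma,\qquad\int_{|Y-X|<\ell}dy\le C\ell^n(\ell/\rho)^\sigma .
\]
The first bound holds because $\Sigma$ is a Lipschitz domain in $\partial E$, and the second follows from \eqref{nu}. The kernel has size $\ell^{-n-s-N}$ on the shell, whose contribution is therefore at most
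\begin{equation}\label{shell}
C\Lambda\,(\ell/\rho)^{1-\sigma-N(1-\gamma)}.
\end{equation}
For $\ell\ge\rho$ we use $|w_i|\le C\ell^\sigma$ and obtain $C\Lambda(\rho/\ell)^{s+N(1-\sigma)}$.

On a shell, derivatives in $X$ fall only on the kernel and on the $w_i(x)$. Taking $j\ge1$ of them multiplies these bounds by at most $C\delta^{-j}(\delta/\min\{\ell,\rho\})^\gamma$. In $\B_{c\delta}(X)$ all the data are smooth at scale $\delta$. There we use the increment of a graph coordinate as the variable of integration. The integrand and its derivatives in $X$ have an odd leading part of degree $-n-s$ and an integrable remainder. By \eqref{nu}, this piece and its $j$-th derivatives are bounded by $(\delta/\rho)^{-\e}\delta^{-j}$ times \eqref{shell} with $\ell=\delta$.

For $j=0$ the sum is dominated by $\ell\approx\rho$. For $j\ge1$ it is dominated by $\ell\approx\delta$, since $\gamma>1-\sigma$. As $\gamma$ is arbitrarily close to $1$, the claim follows.

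Now let $N=0$. The part of the integral outside $\B_{c\rho}(X)$ has size $\rho^{-s}$ and is smooth at scale $\rho$. In the remaining part, cut off radially about the point of evaluation, we add and subtract the tangent half-space at that point. The half-space contributes a smooth function of $X/\rho$ and $\nu(X)$, of size $\rho^{-s}$, because the leading part of $\K$ is even. By \eqref{nu} this is $O_\sigma(\rho^{-s})$, which suffices since $\sigma>1-\sigma$.

Write $\partial E$ as the graph of a function $\psi$, as in Lemma~\ref{geo}(ii), and $X=(z,\psi(z))$. What is left is the integral in $z'$ of
\[
\Theta:=\psi(z')-\psi(z)-\nabla\psi(z)\cdot(z'-z)
\]
times the average of $\K$ over the segment between the graph and its tangent plane. For $|z'-z|\approx\ell\ge c\delta$ and $j\ge1$, we have
\[
|\Theta|\le C\ell(\ell/\rho)^\sigma,\qquad|D_z^j\Theta|\le C\ell\,(\delta/\rho)^{\sigma-\e}\delta^{-j}.
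\]
So the shell contributes $C\ell^{-s}(\ell/\rho)^\sigma$ to the value and $C\ell^{-s}(\delta/\rho)^{\sigma-\e}\delta^{-j}$ to the $j$-th derivatives. For $|z'-z|\le c\delta$ we differentiate with $z'-z$ fixed, and then $|D^j\Theta|\le C|z'-z|^2(\delta/\rho)^{\sigma-\e}\delta^{-1-j}$ for $j\ge0$. Summing, and recalling that $\sigma-s=1-\sigma$, we obtain $O_{1-\sigma}(\rho^{-s})$.
\end{proof}

The main estimate says that each tangential derivative after the first costs a factor $1/r_x$, where
\[
r_x:=d(x)+|J(\bar x)|^{1-\sigma}.
\]
Near a small jump, $r_x$ is much larger than $\rho$.

\begin{proposition}\label{tang}
For every $k\ge1$ and all tangent fields $\xi_1,\dots,\xi_k$,
\[
\xi_k\cdots\xi_1v=O_1\big(r_x^{1-k}\rho^\sigma\big).
\]
\end{proposition}

\begin{proof}
Let $k=1$. The function $\xi_1v$ is bounded, and $L(\xi_1v)=O_{1-\sigma}(\rho^{-s})$ by \eqref{lin} and Lemma~\ref{multi}. Since $\rho^{-s}=\rho^{-\sigma}\rho^{1-\sigma}$, Corollary~\ref{decay} with $r=1$ gives $|\xi_1v|\le C\rho^\sigma$. We conclude by Proposition~\ref{schauder}. In particular $|\nabla J|\le C|J|^\sigma$, and so
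\begin{equation}\label{alip}
|J|^{1-\sigma}\ \text{ is Lipschitz.}
\end{equation}

Let $k\ge2$, and assume the result for fewer than $k$ fields. Fix $x\in\Omega$ near the origin and set
\[
x_0:=\bar x,\qquad h:=|J(x_0)|,\qquad r:=c_1h^{1-\sigma},
\]
with $c_1$ small. If $d(x)\ge r/4$, then $d\approx\delta\approx\rho\approx r_x$, and the claim at $x$ follows by differentiating the estimate for $k-1$ fields. So we assume that $d(x)<r/4$, and in particular that $h>0$. By \eqref{alip}, for $y\in\Omega\cap B_{2r}(x_0)$,
\[
|J(\bar y)|\approx h,\qquad r_y\approx r,\qquad ch\le\rho\le Cr .
\]

\emph{Step 1: the equation.} Multiply $\xi_2,\dots,\xi_k$, but not $\xi_1$, by a standard cutoff supported in $B_r(x_0)$ and equal to $1$ in $B_{r/2}(x_0)$. For $A\subset\{1,\dots,k\}$, let $w_A$ be obtained by applying to $v$ the new fields $\xi_i$, $i\in A$, in increasing order of $i$. Let $\K_A$ be obtained in the same way by applying the $D_{\xi_i}$ to $K$. Then $r^{|A\setminus\{1\}|}\K_A$ has scale $r$. By the inductive hypothesis and the Leibniz rule,
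\[
r^{|A|-1}w_A=O_1(\rho^\sigma)\qquad\text{if }1\le|A|<k .
\]
Let $w:=w_{\{1,\dots,k\}}$, which is supported in $B_r(x_0)$. The field $(\xi_k,\xi_ku)$ is bounded and tangent to $\Sigma$, so
\begin{equation}\label{crude}
|w|\le C_{h,\e}\,\delta^{-\e}\qquad\text{for every }\e>0 .
\end{equation}
In particular $w\in L^1$, and we may apply \eqref{leib} $k$ times to the equation $I[K]=0$. This gives
\begin{equation}\label{eqk}
Lw=-\sum I[\K_B;w_{A_1},\dots,w_{A_N}].
\end{equation}
The sum runs over all $B\subset\{1,\dots,k\}$ and all partitions of its complement into $N\ge0$ nonempty sets $A_i$, except the one with $B=\varnothing$ and $N=1$.

By Lemma~\ref{multi}, wherever $ch\le\rho\le Cr$, each term of \eqref{eqk} is $O_{1-\sigma}(\mu\,r^{1-k}\rho^{-\sigma})$, with
\[
\mu=\rho^{1-\sigma}\quad\text{if }N=0,\qquad\quad\mu=(r\rho^{\sigma-1})^{N-1}\approx(h/\rho)^{(1-\sigma)(N-1)}\quad\text{if }N\ge1 .
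\]
In all cases $\mu\le C$, so that at these points
\begin{equation}\label{rhs}
Lw=O_{1-\sigma}(r^{1-k}\rho^{-\sigma}).
\end{equation}

\emph{Step 2: a uniform bound.} By \eqref{nu} and \eqref{crude}, $\nu_{n+1}w$ tends to zero on $\Gamma$. Hence \eqref{bh} shows that $w$ is bounded, with a bound that may depend on $h$. We can then apply Lemma~\ref{MP} to $\pm w-Cr^{1-k+\sigma}\chi$. By \eqref{kill} and \eqref{rhs}, we obtain
\[
|w|\le Cr^{1-k}r^\sigma,
\]
with $C$ independent of $h$.

\emph{Step 3: decay.} The terms with $N=1$ obey a better bound in $B_{r/4}(x_0)$. For them $B\ne\varnothing$. When both variables lie over $B_{r/2}(x_0)$, the kernel $\K_B$ coincides with the kernel of scale $1$ built from the original fields. By Lemma~\ref{multi}, that kernel contributes at most $Cr^{1-|A_1|}\rho^{-\sigma}\le Cr^{2-k}\rho^{-\sigma}$. The difference of the two kernels is supported in $\{|Y-X|\ge r/4\}$ and contributes at most $Cr^{1-k}r^{-\sigma}$.

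Since $r\le C(h/\rho)^{1-\sigma}$, collecting all the terms we get
\[
|Lw|\le Cr^{1-k}\rho^{-\sigma}\big((h/\rho)^{1-\sigma}+(\rho/r)^{1-\sigma}\big)\qquad\text{in }\Omega\cap B_{r/4}(x_0).
\]
Both $h/\rho$ and $\rho/r$ are bounded there. Corollary~\ref{decay}, with radius $r/4$, gives $|w(x)|\le Cr^{1-k}\rho^\sigma$.

The cutoff equals $1$ near $x$, and $x$ was arbitrary. We have thus proved that $|\xi_k\cdots\xi_1v|\le Cr_x^{1-k}\rho^\sigma$ at every point, for the original fields. By the Leibniz rule, the localized function $w$ then satisfies $|w|\le Cr^{1-k}\rho^\sigma$ everywhere. Together with \eqref{rhs}, this allows us to apply Proposition~\ref{schauder} to $r^{k-1}w$ at $X$, which completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MAIN}]
Use coordinates $(x',d)$ near the origin, where $x'$ is a coordinate for $\bar x\in\partial\Omega$. The coordinate fields in $x'$ are tangent. By Proposition~\ref{tang} and \eqref{rho},
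\[
|D^k_{x'}v(x',d)|\le C_k\big(d+|J(x')|^{1-\sigma}\big)^{1-k}\big(d+|J(x')|\big)^\sigma .
\]
As $d\to0$, the functions $v(\cdot,d)$ converge uniformly to $J$. Hence $J$ is smooth in $\{J\ne0\}$, and there $|D^kJ|\le C_k|J|^{1-k(1-\sigma)}$. This is \eqref{m2}.

By \eqref{alip}, the function $a:=|J|^{1/p}$ is Lipschitz, which gives \eqref{m3}.

Finally, write $p=k+\alpha$ with $\alpha\in(0,1]$. We have $|D^jJ|\le Ca^{p-j}$ in $\{a>0\}$. For $j\le k$, extend $D^jJ$ by zero to $\{a=0\}$. These extensions are continuous. For $j<k$ they vanish to order $p-j>1$ on $\{a=0\}$, so they are differentiable there with zero derivative. Hence $J\in C^k$.

Take two points with $a(y')\le a(x')$. If $|x'-y'|<c\,a(x')$, then $a\approx a(x')$ on the segment joining them, and
\[
|D^kJ(x')-D^kJ(y')|\le Ca(x')^{\alpha-1}|x'-y'|\le C|x'-y'|^\alpha .
\]
Otherwise the left-hand side is at most $Ca(x')^\alpha\le C|x'-y'|^\alpha$. This proves \eqref{m1}.
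\end{proof}

\section{Proof of Theorem~\ref{SHARP}}\label{S6}

Let $\Omega:=\R^{n-1}\times(0,4)$ and $g(x):=\eta(x_n)\arctan x_1$, where $\eta\in C_c^\infty((-3,-2))$ is nonnegative and not identically zero.

Exhaust $\Omega$ by bounded smooth domains $\Omega_j$ that are symmetric in $x_1$. By \cite[Theorem 1.11]{CL}, there is a unique $s$-minimal graph $u_j$ in $\Omega_j$ with datum $g$, and it is bounded. It is odd in $x_1$ by uniqueness, and $|u_j|\le\sup|g|$ by comparison with half-spaces \cite{CRS}. By (F1) and the closedness of the class of minimizers \cite{CRS}, a subsequence converges to a bounded $s$-minimal graph $u$ in $\Omega$, odd in $x_1$. All the previous estimates hold for $u$, uniformly along $\partial\Omega$, and $v=u$ in $\Omega$. We apply the results of Section~\ref{S4} after the fixed dilation of Section~\ref{S2}.

Let $w$ be equal to $\partial_1u$ in $\Omega$ and to $\partial_1g\ge0$ outside $\Omega$. By Corollary~\ref{lip}, $w$ is bounded. Differentiating \eqref{EL} along translations, as in Lemma~\ref{diff}, gives $Lw=0$ in $\Omega$.

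\begin{lemma}\label{pos}
We have $w>0$ in $\Omega$.
\end{lemma}

\begin{proof}
Suppose that $\inf w=-M<0$. Given $x_*\in\Omega$, let $\zeta$ be a bump of small fixed width with $0\le\zeta\le1=\zeta(x_*)$. For $\e\in(0,M)$ set $\tilde w:=(-w-M+\e\zeta)\chi_\Omega$. Outside $\Omega$ we have $-w-M+\e\zeta\le\e-M$. So, by \eqref{kill} and \eqref{near},
\[
L\tilde w\ge\big(c(M-\e)-C\e\big)\rho^{-2\sigma}\ge0\qquad\text{in }\Omega,
\]
provided that $\e=c'M$ with $c'$ small and independent of $x_*$. Moreover, $\tilde w\le0$ outside the support of $\zeta$. By Lemma~\ref{MP}, or by the ordinary maximum principle if this support lies in $\Omega$, we get $\tilde w\le0$. Thus $w(x_*)\ge-M+\e$ for every $x_*$, a contradiction.

Hence $w\ge0$. Since $w\not\equiv0$ and $Lw=0$, it cannot vanish at any point of $\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{SHARP}]
The function $\tau\mapsto f(\tau e_1)$ is odd and nondecreasing. In particular $f(0)=0$, and \eqref{m3} gives $|f(x)|\le C|x|^p$ on $\{x_n=0\}$. This is the upper bound.

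Since $p>1$, by \eqref{rho} we can fix $r$ so small that $\Omega\cap B_{2r}\cap\{\rho\ge t_0r\}$ has compact closure in $\Omega$. By Lemma~\ref{pos}, $w$ is bounded below by a positive constant on this set.

For $x_0\in\partial\Omega\cap B_r$, take $U$ and $b_-$ from Lemma~\ref{barrier}. By (iii), there is $\lambda>0$, independent of $x_0$, such that $\lambda b_-\le w$ outside $U$. By (i) and Lemma~\ref{MP}, the same holds in $U$. Then (iv) provides constants $M$ and $d_0>0$ such that
\[
\partial_1u(x_0+de_n)\ge c\,d^\sigma\qquad\text{whenever }M|f(x_0)|<d\le d_0 .
\]

Let $\tau>0$ be small and let $Mf(\tau e_1)<d\le d_0$. By monotonicity, the last inequality applies to every $x_0$ on the segment from $0$ to $\tau e_1$. Since $u(de_n)=0$, integration gives
\begin{equation}\label{low}
u(\tau e_1+de_n)\ge c\,\tau d^\sigma .
\end{equation}
By \eqref{rho}, the left-hand side is at most $Cd$, so $d\ge c\tau^p$. Letting $d$ decrease to $Mf(\tau e_1)$, we obtain $f(\tau e_1)\ge c\tau^p$. The choice $d=\tau$ is also admissible in \eqref{low}, and gives $u(\tau e_1+\tau e_n)\ge c\tau^{\frac{3+s}2}$.

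Finally, suppose that $f\in C^q$ near the origin, with $q>p$. Then $f(\tau e_1)$ is a polynomial in $\tau$ up to an error $o(|\tau|^p)$. Since $f(\tau e_1)$ is odd and comparable to $\tau^p$ for $\tau>0$, the exponent $p$ must be an odd integer.
\end{proof}

\end{document}
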